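\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\girth}{\operatorname{girth}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\bpr}{\noindent\textbf{Proof}: ~}
\newcommand{\epr}{~$\blacksquare$\medskip}

\title{Generalized expanders of bounded degree, coarse embeddings into $L^p$ and the Haagerup Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finitely generated group which acts properly by affine
isometries on $\ell^p$ for every $p>2$, but does not coarsely embed into a
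Hilbert space. More generally, we determine which sets of exponents occur as
the set of $p$ for which a finitely generated group, or a sequence of graphs
of bounded degree, coarsely embeds into $L^p$. Our groups do not have the
Haagerup Property, and yet none of their infinite subsets has relative
Property T. This answers questions of Tessera, of Arzhantseva and Tessera, and
of Cornulier.
\end{abstract}

\section{Introduction}

\subsection{Obstructions to coarse embeddings in bounded geometry}

By a theorem of Tessera \cite{T} (see also Ostrovskii \cite{Ost}), the failure
of a metric space to coarsely embed into $L^p$ is always witnessed by
\emph{generalized expanders}. These are finite subsets carrying probability
measures on pairs of more and more distant points, with respect to which
Lipschitz maps to $L^p$ have bounded $p$-th moments. The obstruction depends
on the exponent, as there is no coarse embedding of $\ell^p$ into $L^q$ when
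$p>q\geq2$ \cite{JR,MN2}. However, the finite sets responsible for this are
grids of growing dimension, which do not have bounded geometry.

The problem of finding a subset of $L^p$ with bounded geometry which does not
coarsely embed into a Hilbert space was raised in \cite[\S1.1]{T}, and again
for graphs of bounded degree in \cite[\S8]{AT1}. Expanders are of no use here,
since they embed into no $L^p$ \cite{Mat}. Non-embeddable spaces of bounded
geometry without expanders are now known: box spaces were constructed by
Arzhantseva and Tessera \cite{AT1} and by Delabie and Khukhro \cite{DK}, and
finitely generated groups in \cite{AT2}. To our knowledge, none of them has
been shown to embed into an $L^p$-space, and the main example of \cite{AT1}
does not.

We solve this problem, and describe completely how Tessera's criterion depends
on $p$ in bounded geometry. Every behavior which is possible for a metric
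space already occurs for Cayley graphs of degree $40$, and for a finitely
generated group. In particular, the groups embeddable into some $\ell^p$, for
which Kasparov and Yu proved the Novikov conjecture \cite{KY}, form a strictly
larger class than those embeddable into a Hilbert space.

\subsection{Obstructions to the Haagerup Property}

An infinite subset with relative Property T prevents a group from having the
Haagerup Property. Cornulier asked whether this is the only obstruction
\cite[Question~2.1.5]{C}. The answer is negative if subsets are replaced by
subgroups \cite{C}, or by diffuse subalgebras of the group von Neumann algebra
\cite{CI}. It is positive if they are replaced by sequences of probability
measures going to infinity: this is the equivariant form of Tessera's theorem.

We answer Cornulier's question in the negative. Thus the measures in Tessera's
theorem cannot in general be chosen to be Dirac masses, even for groups which
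do not coarsely embed into a Hilbert space.

\section{Statement of results}

\subsection{Generalized expanders of bounded degree}

Coarse embeddings of a sequence of metric spaces are understood to have
control functions independent of the index. Consider the set of
$p\in[1,\infty)$ such that a given space, or sequence of spaces, coarsely
embeds into an $L^p$-space. A Hilbert space embeds isometrically into an
$L^p$-space for every $p$, and $L^q$ coarsely embeds into $L^p$ when $q\leq p$
\cite[Remark~5.10]{MN1}. So this set is either $[1,\infty)$, as for a point, or
one of the following:
\begin{equation}\label{list}
I=(q,\infty)\ \text{ with } q\geq2,\qquad
I=[q,\infty)\ \text{ with } q>2,\qquad I=\emptyset .
\end{equation}
Our first result says that bounded geometry imposes no further restriction.

\begin{thm}\label{graphs}
Let $I$ be as in (\ref{list}). There is a sequence $(X_n)$ of finite
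$40$-regular Cayley graphs which coarsely embeds into $\ell^p$ for every
$p\in I$, and into no $L^p$-space for $p\notin I$.

More precisely, there are symmetric probability measures $\mu_n$ on $X_n^2$,
supported on pairs at distance at least $3^n/8$, such that for every
$p\in[2,\infty)\setminus I$ and every map $F:X_n\to L^p$,
\begin{equation}\label{poincare}
\sum_{x,y}\|F(x)-F(y)\|^p\mu_n(x,y)\leq
\frac{C}{|X_n|}\sum_{x\sim y}\|F(x)-F(y)\|^p,
\end{equation}
where $C$ depends only on $p$ and $I$.
\end{thm}

Take $I=[p,\infty)$, translate the images of the $X_n$ far apart, and pass to
a net of their union. This gives the following.

\begin{cor}
For every $2<p<\infty$, the space $\ell^p$ has a subset of bounded geometry
which does not coarsely embed into $L^q$ for any $1\leq q<p$.
\end{cor}

\subsection{Proper actions and relative Property T}

A subset $\Omega$ of a countable group $G$ has \emph{relative Property T} if
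normalized positive definite functions on $G$ which tend to $1$ pointwise must
do so uniformly on $\Omega$. Here is our main result.

\begin{thm}\label{groups}
Let $I$ be as in (\ref{list}). There is a finitely generated group $G$ such
that
\begin{itemize}
\item[(i)] for $p\in I$, $G$ has a metrically proper affine isometric action
on $\ell^p$;
\item[(ii)] for $p\in[1,\infty)\setminus I$, $G$ does not coarsely embed into
any $L^p$-space;
\item[(iii)] no infinite subset of $G$ has relative Property T.
\end{itemize}
Moreover, $G$ is a central extension of a group with the Haagerup Property by
a direct sum of copies of $\Z/3$.
\end{thm}

Orbit maps of proper actions are coarse embeddings, and $2\notin I$. Hence:

\begin{cor}
There is a finitely generated group without the Haagerup Property in which
every subset with relative Property T is finite.
\end{cor}

The exponents $p$ for which a group acts properly on an $L^p$-space form an
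interval \cite{MS}, and Theorem~\ref{groups} realizes each set (\ref{list}) in
this way too. Groups without the Haagerup Property acting properly on some
$\ell^p$ were known, for instance infinite hyperbolic Kazhdan groups \cite{Y},
but those do coarsely embed into a Hilbert space. We do not know whether $G$
can be chosen finitely presented.

\subsection{Comparison with earlier constructions}

Our graphs carry a free action of $A=(\Z/3)^N$. For each basis vector $e_j$ of
$A$, there is a Lipschitz function separating $x$ from $e_jx$ by about $m$.
Together, these functions give a Lipschitz map to $\ell^p$ which separates the
points of each orbit by about $mN^{-1/p}$. A Poincar\'e inequality, modelled
on the metric cotype inequality of Mendel and Naor \cite{MN2}, shows that one
cannot do better.

To keep the degree bounded we use semidirect products with expanders, in the
spirit of \cite{ALW}. These expanders must then be destroyed. As in
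\cite{AT1,DK}, we do so with homology covers, whose embeddability was
discovered in \cite{AGS}. The new point is that the Poincar\'e inequality
survives. Indeed, squaring a function removes the signs introduced by a
$\Z/2$-homology cover, while it merely permutes the characters of $A$.

To pass from graphs to groups, we use a diagonal product of wreath products
(compare \cite{BZ}), the solution of the Kadison--Singer problem \cite{MSS},
and two small cancellation theorems of Osajda \cite{Os1,Os2}, the second of
which builds on \cite{AO}. None of this is needed for Theorem~\ref{graphs}.

\section{A general setting, and a quantitative Poincar\'e inequality}

\subsection{Graphs with a spectral gap depending on a character}

Let $A=(\Z/3)^N$, with basis $e_1,\dots,e_N$. For a character $\chi$ of $A$,
let $|\chi|$ be the number of $j$ such that $\chi(e_j)\neq1$.

An \emph{$A$-graph of rank $k$} is a nonempty finite set $X$ with $k$
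permutations $x\mapsto x\tau_i$ and a free action of $A$ commuting with them.
We draw an edge from $x$ to $x\tau_i$ for each pair $(x,i)$. This gives a
$2k$-regular graph, possibly with loops and multiple edges, and $X\to X/A$ is
a covering. Norms of functions on finite sets are taken with respect to the
uniform probability unless otherwise stated, and we put
$$\|\nabla f\|_p^p=\sum_{i=1}^k\E_x|f(x\tau_i)-f(x)|^p .$$
A function $f:X\to\C$ has \emph{type $\chi$} if $f(ax)=\chi(a)f(x)$ for all
$a\in A$ and $x\in X$.

\begin{defn}
Let $0<c\leq1\leq m$. An $A$-graph has a \emph{$(c,m)$-gap} if, for every
$\chi$ and every $f$ of type $\chi$,
$$\|\nabla f\|_2^2\geq c\min(1,|\chi|/m^2)\,\|f\|_2^2 .$$
\end{defn}

In this case a function with zero gradient has no component of nontrivial
type. So every connected component of $X$ is $A$-invariant, and is itself an
$A$-graph with a $(c,m)$-gap.

\subsection{The Poincar\'e inequality}

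\begin{prop}\label{extrap}
Let $X$ be an $A$-graph of rank $k$ with a $(c,m)$-gap, and let
$2\leq p<\infty$. Every map $F$ from $X$ to an $L^p$-space satisfies
$$\frac1N\sum_{j=1}^N\E_x\|F(e_jx)-F(x)\|^p\leq
C\Big(1+\frac{m^p}{N}\Big)\sum_{i=1}^k\E_x\|F(x\tau_i)-F(x)\|^p,$$
where $C$ depends only on $p$, $c$ and $k$.
\end{prop}

\bpr Throughout, $C$ denotes a constant depending only on $p,c,k$. By
integration, it is enough to treat a scalar function $f$. Put
$\partial_jf(x)=f(e_jx)-f(x)$. Given $\chi$, write $u=|\chi|/m^2$ and
$v=\min(1,u)$. If $f$ has type $\chi$, then
$$\sum_j\|\partial_jf\|_2^2=3m^2u\|f\|_2^2 .$$
As $|\chi|/N\leq(1+m^2/N)v$, the case $p=2$ follows by orthogonality of the
types. Assume now that $p>2$.

We use two commuting Markov operators. The first is
$$Mf(x)=\frac12f(x)+\frac1{4k}\sum_i\big(f(x\tau_i)+f(x\tau_i^{-1})\big).$$
On functions of type $\chi$ we have $0\leq M\leq e^{-\kappa v}$, where
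$\kappa=c/4k$. The second is $Tf(x)=\E_af(ax)$, where the coordinates of $a$
are independent, each being set to $0$ with probability $e^{-1/m^2}$ and
chosen uniformly otherwise. On functions of type $\chi$, it is multiplication
by $e^{-u}$. Let $r=\lceil p\rceil$ and write
\begin{equation}\label{split}
f=(1-T)^rf+Tg,\qquad g=\sum_{i=0}^{r-1}(1-T)^if .
\end{equation}
Since $T$ commutes with the $\tau_i$, we have
$\|\nabla g\|_p\leq2^r\|\nabla f\|_p$.

\smallskip\noindent\emph{The first term.} For an integer $t\geq0$, the
operator $(1-T)^rM^t$ has norm at most $2^r$ on $L^\infty$, and at most
$\sup_{0\leq v\leq1}v^re^{-\kappa tv}\leq C(1+t)^{-r}$ on $L^2$. By the
Riesz--Thorin theorem, its norm on $L^p$ is at most $C(1+t)^{-2}$. One checks
on each type that $(1-T)^r=\sum_{t\geq0}(1-T)^rM^t(1-M)$. Hence
\begin{equation}\label{first}
\|(1-T)^rf\|_p\leq C\|(1-M)f\|_p\leq C\|\nabla f\|_p .
\end{equation}

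\noindent\emph{The second term.} Consider the operator
$R_th=(\partial_jTM^th)_{j\leq N}$, its target having the norm
$(\sum_j\|h_j\|_p^p)^{1/p}$. For the exponent $\infty$, its norm is at most
$2$. For the exponent $2$, note that $R_t$ vanishes on the trivial type and
that $ue^{-2u}\leq v$. So the square of its norm is at most
$$\sup_{m^{-2}\leq v\leq1}3m^2ve^{-2\kappa tv}\leq
\frac{Cm^2}{1+t}\,e^{-\kappa t/m^2}.$$
Interpolating again, we get
\begin{equation}\label{Rt}
\|R_t\|_{p\to p}\leq Cm^{2/p}(1+t)^{-1/p}e^{-\kappa t/(pm^2)} .
\end{equation}

Next, for $t=1,2,4,8,\dots$ we have the Markov type estimate
\begin{equation}\label{markov}
\|g-M^tg\|_p\leq C\sqrt t\,\|\nabla g\|_p .
\end{equation}
We recall its proof from \cite{NPSS}, the case $t=1$ being clear. Let $(x_s)$
be the stationary reversible chain with transition operator $M$. Then
$$g(x_t)-g(x_0)=\sum_{s<t,\ s\text{ odd}}\big(g(x_{s+1})-Mg(x_s)\big)
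-\sum_{s<t,\ s\text{ odd}}\big(g(x_{s-1})-Mg(x_s)\big).$$
These are sums of martingale differences, for the chain and its time reversal
respectively, and each term has $L^p$-norm at most $2\|\nabla g\|_p$. By
Burkholder's inequality both sums have norm at most $C\sqrt t\|\nabla g\|_p$.
Conditioning on $x_0$ gives (\ref{markov}).

Finally, write
$$g=(g-Mg)+\sum_{t=1,2,4,\dots}M^t(g-M^tg)+\lim_{t\to\infty}M^tg .$$
The limit is $A$-invariant, so it is killed by $R_0$. Since $R_0M^t=R_t$ and
$p>2$, (\ref{Rt}) and (\ref{markov}) give
$$\Big(\sum_j\|\partial_jTg\|_p^p\Big)^{1/p}\leq
Cm^{2/p}\Big(1+\sum_{t=1,2,4,\dots}t^{\frac12-\frac1p}e^{-\kappa t/(pm^2)}\Big)
\|\nabla g\|_p\leq Cm\|\nabla f\|_p .$$
Each $\partial_j$ has norm at most $2$, so this estimate, (\ref{split}) and
(\ref{first}) prove the proposition.\epr

\subsection{Two operations which preserve the gap}

The first operation makes the girth large.

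\begin{lem}\label{girth}
Given $k$ and $c$, there are $c',C>0$ with the following property. Let $X$ be
a connected $A$-graph of rank $k$ with a $(c,m)$-gap, and let $R>0$. There is
a connected $A$-graph $X'$ of rank $k+2$ with a $(c',m)$-gap such that
$Z=X'/A$ satisfies
$$\girth Z\geq R,\qquad \diam Z\leq C\girth Z .$$
It comes with an $A$-equivariant map $X'\to X$ which commutes with
$\tau_1,\dots,\tau_k$ and is invariant under $\tau_{k+1},\tau_{k+2}$.
\end{lem}

\bpr Fix $g_1,\dots,g_{k+2}\in\SL_2(\Z)$ which freely generate a free group.
Let $\Sigma=\SL_2(\F_l)$ for a large prime $l$, and $X'=X\times\Sigma$. Set
$(x,h)\tau_i=(x\tau_i,hg_i)$ for $i\leq k$, and $(x,h)\tau_i=(x,hg_i)$ for
$i>k$.

By the theorem of Bourgain and Gamburd \cite{BG}, the Cayley graphs of
$\Sigma$ with respect to $g_{k+1},g_{k+2}$ form a family of expanders for
large $l$. So $X'$ is connected, of diameter at most $\diam X+C_1\log l$, with
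$C_1$ depending only on $k$. A nontrivial reduced word of length $t$ in the
$g_i$ is a nonidentity integer matrix whose entries are at most exponential in
$t$. As in \cite{Mar}, it follows that $\girth Z\geq c_1\log l$, with $c_1>0$
depending only on $k$. This gives both inequalities once $l$ is large.

Let $f$ have type $\chi$, and put $\bar f(x)=\E_hf(x,h)$. Expansion gives
$\|f-\bar f\|_2^2\leq C_2\|\nabla f\|_2^2$, with $C_2$ depending only on $k$.
The function $\bar f$ on $X$ has type $\chi$, and
$\|\nabla\bar f\|_2\leq\|\nabla f\|_2$ by convexity. As
$\|f\|_2^2=\|f-\bar f\|_2^2+\|\bar f\|_2^2$, we can take
$c'=(C_2+1/c)^{-1}$.\epr

The \emph{homology cover} $Y$ of a finite connected graph $Z$ is the covering
associated with the map $\pi_1(Z,z_0)\to H_1(Z;\F_2)$. Its vertices are the
pairs $(z,\gamma)$, where $\gamma$ is a set of edges of $Z$ whose boundary
modulo $2$ is $z+z_0$. Crossing an edge adds this edge to $\gamma$ modulo $2$.
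Let $h(z,\gamma)$ be the indicator function of $\gamma$. The map $h$ is
$1$-Lipschitz for every $\ell^p$-norm, and as observed in \cite{AGS},
\begin{equation}\label{walls}
\|h(y)-h(y')\|_{\ell^p}^p\geq\min\big(d_Y(y,y'),\girth Z\big).
\end{equation}
Indeed, let $y=(z,\gamma)$ and $y'=(z',\gamma')$. If $\gamma+\gamma'$ has
fewer than $\girth Z$ edges, then it is a forest with boundary $z+z'$. It is
therefore a path from $z$ to $z'$, possibly empty, which lifts to a path from
$y$ to $y'$.

The next lemma is the key to the construction.

\begin{lem}\label{square}
Let $X$ be a connected $A$-graph with a $(c,m)$-gap, and let $Y$ be the
homology cover of $Z=X/A$. The fiber product $\widehat X=X\times_ZY$ is a
connected $A$-graph of the same rank, with a $(c/4,m)$-gap, and
$\widehat X/A=Y$.
\end{lem}

\bpr The group $B=H_1(Z;\F_2)$ acts on $\widehat X$, commuting with $A$ and
with the $\tau_i$. We have $\widehat X/B=X$ and $\widehat X/A=Y$. By
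orthogonality, it is enough to check the gap for a function $f$ of type $\chi$
which also transforms under a character of $B$. This character takes the
values $\pm1$.

Let $\sigma(z)=z^2/|z|$ for $z\in\C$, with $\sigma(0)=0$. This map preserves
the modulus and doubles the argument, so it is $2$-Lipschitz. The function
$\sigma\circ f$ is $B$-invariant, hence is a function on $X$, and its type is
$\chi^2$. Since $A$ has exponent $3$, we have $|\chi^2|=|\chi|$. Therefore
$$4\|\nabla f\|_2^2\geq\|\nabla(\sigma\circ f)\|_2^2\geq
c\min(1,|\chi|/m^2)\|f\|_2^2 .$$
The components of $\widehat X$ are thus $A$-invariant. As $Y$ is connected, so
is $\widehat X$.\epr

\section{Proof of Theorem~\ref{graphs}}

For $n\geq1$, let $m_n=3^n$. In the three cases of (\ref{list}), put
respectively
$$N_n=\lceil3^{qn}\rceil,\qquad N_n=\lceil n^{-3q}3^{qn}\rceil,\qquad
N_n=3^{n^2}.$$
These choices ensure that
\begin{equation}\label{param}
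n^{-2}m_nN_n^{-1/p}\to\infty\ \text{ if }p\in I,\qquad
\sup_n m_n^p/N_n<\infty\ \text{ if }p\notin I .
\end{equation}

\subsection{A family of finite groups}

The group $\SL_3(\Z)$ is generated by nine involutions
$\sigma_1,\dots,\sigma_9$. One can take the three diagonal matrices
$\delta_i$, with entry $1$ at place $i$ and $-1$ at the other two places, and
the six products $\delta_iE_{ij}$, where $E_{ij}$ is the elementary matrix
with entry $1$ at $(i,j)$. Let $\Lambda_0$ be the free product of $18$ groups
of order $2$, with generators $s_1,\dots,s_{18}$.

Choose pairwise distinct primes $l_{n,j}$, for $n\geq1$ and $1\leq j\leq N_n$.
Let $Q_{n,j}=\SL_3(\F_{l_{n,j}})$, and let $V_{n,j}$ be the group of functions
$Q_{n,j}\to\Z/m_n$, with the action $(g\cdot v)(x)=v(g^{-1}x)$. Put
$$P_n=\prod_{j=1}^{N_n}V_{n,j}\rtimes Q_{n,j}.$$
Let $e_{n,j}\in V_{n,j}$ be the constant function $m_n/3$. These elements form
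a basis of a central subgroup $A_n\cong(\Z/3)^{N_n}$ of $P_n$.

Let $z\in Q_{n,j}$ be a permutation matrix of order $3$. Working on each coset
of $\langle z\rangle$, choose $\omega_{n,j}\in V_{n,j}$ with values in
$\{0,1,2\}$ such that $z\cdot\omega_{n,j}-\omega_{n,j}$ is everywhere $1$
modulo $3$. Then
\begin{equation}\label{omega}
\frac{m_n}3\,(gz\cdot\omega_{n,j}-g\cdot\omega_{n,j})=e_{n,j}
\qquad\text{for all }g\in Q_{n,j}.
\end{equation}
Define $\psi_n:\Lambda_0\to P_n$ as follows. In the $j$-th factor, for
$1\leq i\leq9$, send $s_i$ to $\sigma_i$, and $s_{9+i}$ to its conjugate
$(\omega_{n,j}-\sigma_i\cdot\omega_{n,j},\sigma_i)$ by $\omega_{n,j}$.

If the $j$-th component of $x\in P_n$ is $(v,g)$, put
$\theta_{n,j}(x)=\exp(2\pi\mathrm{i}\,v(1)/m_n)$. For $1\leq i\leq18$ and
$a=(a_j)\in A_n$, we have
\begin{equation}\label{theta}
|\theta_{n,j}(x\psi_n(s_i))-\theta_{n,j}(x)|\leq\frac{4\pi}{m_n},\qquad
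\theta_{n,j}(ax)=e^{2\pi\mathrm{i}a_j/3}\,\theta_{n,j}(x).
\end{equation}

\begin{lem}\label{finite}
There is an absolute constant $c_0\in(0,1]$ with the following property. Let
$\rho$ be a finite dimensional unitary representation of
$P_1\times\dots\times P_n$ in which $A_n$ acts by a character $\chi$, and let
$\Lambda_0$ act through $(\psi_1,\dots,\psi_n)$. Then every vector $v$
satisfies
$$\sum_{i=1}^{18}\|\rho(s_i)v-v\|^2\geq c_0\min(1,|\chi|/m_n^2)\|v\|^2 .$$
\end{lem}

\bpr Write $P_1\times\dots\times P_n=V\rtimes Q$, where $V$ and $Q$ are the
products of the $V_{k,j}$ and of the $Q_{k,j}$ for $k\leq n$, and let
$\omega=(\omega_{k,j})\in V$. Let $\Pi$ be the orthogonal projection onto the
$Q$-invariant vectors, and $\Pi'=\rho(\omega)\Pi\rho(\omega)^{-1}$. The primes
being distinct, $\SL_3(\Z)$ maps onto $Q$. By Property T of $\SL_3(\Z)$, there
is an absolute $c_1\in(0,1]$ such that the sum in the lemma is at least
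$$c_1\big(\|v-\Pi v\|^2+\|v-\Pi'v\|^2\big)\geq c_1(1-\|\Pi\Pi'\|)\|v\|^2 .$$
We used here the inequality $\|\Pi+\Pi'\|\leq1+\|\Pi\Pi'\|$, valid for any two
orthogonal projections.

For $g\in Q$ we have $\Pi\rho(\omega)\Pi=\Pi\rho(g\cdot\omega)\Pi$. Hence
$$\|\Pi\Pi'\|=\|\Pi\rho(\omega)\Pi\|\leq\|\E_{g\in Q}\,\rho(g\cdot\omega)\|
=\max_\xi\prod_{k,j}\big|\E_{g\in Q_{k,j}}\,\xi(g\cdot\omega_{k,j})\big|,$$
where $\xi$ runs over the characters of $V$ occurring in $\rho$. They all
extend $\chi$. If $\chi(e_{n,j})\neq1$, then by (\ref{omega}),
$\xi(g\cdot\omega_{n,j})$ and $\xi(gz\cdot\omega_{n,j})$ are distinct $m_n$-th
roots of unity, for every $g$. Their mean has modulus at most
$\cos(\pi/m_n)\leq e^{-1/m_n^2}$, and so the same bound holds for the factor
indexed by $(n,j)$. Thus $\|\Pi\Pi'\|\leq e^{-|\chi|/m_n^2}$, and we can take
$c_0=c_1/2$.\epr

\subsection{The graphs}

Right multiplication by the $\psi_n(s_i)$ makes $P_n$ an $A_n$-graph of rank
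$18$. Lemma~\ref{finite}, applied to right translations on functions of type
$\chi$, shows that it has a $(c_0,m_n)$-gap. Apply Lemma~\ref{girth}, with
$R=n+2$, to its component $\psi_n(\Lambda_0)$, and call $Z_n$ the quotient of
the result by $A_n$. Then apply Lemma~\ref{square}. We obtain a connected
$A_n$-graph $X_n$ of rank $20$ with a $(c,m_n)$-gap, where $c$ is absolute,
and $Y_n=X_n/A_n$ is the homology cover of $Z_n$.

The graph $X_n$ is a Cayley graph. Indeed,
$\psi_n(\Lambda_0)\times\SL_2(\F_l)$ and its quotient $Z_n$ correspond to
normal subgroups of the free group of rank $20$. So does $Y_n$, because the
homology cover is characteristic, and hence so does the fiber product. We pull
back the functions $\theta_{n,j}$ to $X_n$. They vary by at most $4\pi/m_n$
along each edge, and still satisfy the second relation of (\ref{theta}).

Let $\mu_n$ be the law of $(x,e_{n,j}^{\pm1}x)$, where $x$, $j$ and the sign
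are uniform. By (\ref{theta}), these two points are at distance at least
$\sqrt3m_n/4\pi\geq3^n/8$. For $p\in[2,\infty)\setminus I$,
Proposition~\ref{extrap} and (\ref{param}) give (\ref{poincare}). Coarse
embeddings of graphs are Lipschitz, so $(X_n)$ does not coarsely embed into an
$L^p$-space. This applies to $p=2$, and hence the conclusion also holds for
$p<2$.

Now let $p\in I$. Denoting by $y$ the image of $x\in X_n$ in $Y_n$, define
$$F_n(x)=h(y)\oplus\big(m_nN_n^{-1/p}\,\theta_{n,j}(x)\big)_{j\leq N_n}\in\ell^p .$$
(Here and below, one returns to real scalars by separating real and imaginary
parts.) The first component is $1$-Lipschitz and the second is
$4\pi$-Lipschitz. Fix $R$ and suppose that $\|F_n(x)-F_n(x')\|\leq R$. For all
but finitely many $n$, we have
$$\girth Z_n>R^p\qquad\text{and}\qquad m_nN_n^{-1/p}>R+4\pi R^p .$$
For such $n$, (\ref{walls}) provides $a\in A_n$ with $d(ax,x')\leq R^p$. The
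second components of $F_n(ax)$ and $F_n(x)$ are then within $R+4\pi R^p$ of
each other. By (\ref{theta}), this forces $a$ to be trivial, so that
$d(x,x')\leq R^p$. The finitely many remaining graphs have bounded diameter.
Hence $d(x,x')$ is bounded in terms of $R$ independently of $n$, and $(F_n)$
is a coarse embedding.\epr

\section{Proof of Theorem~\ref{groups}}

We keep the notation $m_n,N_n,P_n,A_n,\psi_n$. We want to place graphs like
those above in a single group, on which all the functions $\theta_{n,j}$ are
defined. The difficulty is that the cycles of the $n$-th graph must then be
trivial in the finite groups used for all the other graphs.

\subsection{Three known results}

\begin{thm}[{\cite[Corollary~1.5]{MSS}}]\label{KS}
Let $(v_w)$ be a finite family in a finite dimensional Hilbert space, with
$\sum_wv_wv_w^*=1$ and $\|v_w\|^2\leq\delta$. For every $d\geq1$, the index
set has a partition into $d$ parts $U_i$ such that
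$\|\sum_{w\in U_i}v_wv_w^*\|\leq(d^{-1/2}+\delta^{1/2})^2$ for all $i$.
\end{thm}

\begin{thm}[{\cite[Main Theorem and \S3.3]{Os1}}]\label{RF}
There are an integer $D\geq3$ and a finitely generated residually finite group
$\Gamma$ whose Cayley graph contains finite $D$-regular subgraphs of
arbitrarily large girth.
\end{thm}

A \emph{labelling} of a graph by an alphabet $S$ assigns an orientation and a
letter to each edge. Each path is then labelled by a word in $S^{\pm1}$. The
labelling is \emph{reduced} if paths without backtracking have reduced labels.

\begin{thm}[{\cite[Theorems~1 and~5.6, \S6]{Os2}, after \cite{AO}}]\label{SC}
Let $(Z_n)$ be finite connected simplicial graphs, regular of a fixed even
degree at least $4$, with $\girth Z_n\to\infty$ and $\diam Z_n/\girth Z_n$
bounded. After passing to a subsequence, the following hold.
\begin{itemize}
\item[(a)] There is a reduced labelling of $\bigsqcup Z_n$ by a finite
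alphabet such that a path without backtracking in $Z_n$, of length at least
$\girth(Z_n)/24$, shares its label with no other path.
\item[(b)] Given such a labelling, there is an integer $r\geq1$, independent
of $n$, with the following property. Let $Y_n$ be the $r$ times iterated
homology cover of $Z_n$, with the induced labelling. The group generated by
the alphabet, with the labels of the closed paths of all the $Y_n$ as
relators, acts properly on a space with walls.
\end{itemize}
\end{thm}

In \cite{Os2} the last homology cover is preceded by an auxiliary cover which
enlarges the girth. The form given here, with a fixed number of homology
covers, is recorded in \cite[\S2.2, proof of the last proposition]{AT2}. A
proper action on a space with walls yields, for every $1\leq p<\infty$, a
proper affine isometric action on the $\ell^p$-space of the set of
half-spaces.

\subsection{Coloring graphs of large girth}

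Let $W$ be a finite $D$-regular graph. We equip it with the counting measure
and with the Laplacian $\Delta$, so that $\langle\Delta F,F\rangle$ is the sum
of $|F(w)-F(w')|^2$ over all edges. Let $\Pi$ be the spectral projection of
$\Delta$ associated with $[0,1/10]$. When the girth is large, $\Pi$ has small
matrix entries, like the ghost operators of \cite{RW}. This allows us to color
$W$ so that functions in the range of $\Pi$ see all colors equally.

\begin{lem}\label{color}
Let $\eta>0$. If $\girth W$ is large enough in terms of $D$ and $\eta$, then
every subset $U\subset W$ has a partition $U_1,\dots,U_{18}$ such that
$$\Pi1_U\Pi\leq18\,\Pi1_{U_i}\Pi+\eta\qquad\text{for all }i .$$
\end{lem}

\bpr On the $D$-regular tree, the Laplacian is at least
$D-2\sqrt{D-1}>1/6$. For $t<\girth W$, the diagonal entries of the positive
operator $(1-\Delta/2D)^t$ are the same in $W$ as in the tree. So the vectors
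$u_w=\Pi\delta_w$ satisfy
$$\Big(1-\frac1{20D}\Big)^t\|u_w\|^2\leq\Big(1-\frac1{12D}\Big)^t,$$
and $\max_w\|u_w\|$ tends to $0$ as the girth tends to infinity.

Let $B=\Pi1_U\Pi=\sum_{w\in U}u_wu_w^*$ and fix $0<\varepsilon\leq1$. The
vectors $v_w=(B+\varepsilon)^{-1/2}u_w$, for $w\in U$, satisfy
$\sum v_wv_w^*\leq1$ and $\|v_w\|^2\leq\|u_w\|^2/\varepsilon$. Add short
vectors to make this sum equal to $1$, apply Theorem~\ref{KS}, and discard the
added vectors. If the girth is large in terms of $D$ and $\varepsilon$, we get
a partition of $U$ for which the operators $B_i=\Pi1_{U_i}\Pi$ satisfy
$$B_i\leq(1/18+\varepsilon)(B+\varepsilon)\leq B/18+3\varepsilon .$$
Since $\sum_iB_i=B$, it follows that $B_i\geq B/18-51\varepsilon$. It remains
to choose $\varepsilon\leq\eta/1000$.\epr

\subsection{Compatible graphs}

Let $\Gamma$ be given by Theorem~\ref{RF}, with its finite symmetric
generating set $S_\Gamma$. Put $\Lambda=\Gamma*\Lambda_0$ and
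$S_\Lambda=S_\Gamma\cup\{1,s_1,\dots,s_{18}\}$. We choose inductively finite
quotients $\Gamma_n$ of $\Gamma$, and finite $D$-regular subgraphs $W_n$ of
its Cayley graph, as follows.
\begin{itemize}
\item[-] The map $\Gamma\to\Gamma_n$ is injective on each of
$W_1,\dots,W_{n-1}$, and the maps to $\Gamma_1,\dots,\Gamma_{n-1}$ factor
through it.
\item[-] Lemma~\ref{color} applies to $W_n$ with
$\eta_n=c_0/(144\,|\Gamma_n|\,m_n^2)$.
\end{itemize}
Applying that lemma to each fiber of $W_n\to\Gamma_n$, we obtain a coloring
$w\mapsto i(w)\in\{1,\dots,18\}$ of $W_n$.

Let $H_n$ be the quotient of the wreath product
$P_n^{\Gamma_n}\rtimes\Gamma_n$ by the normal subgroup formed by the families
$(a_x)\in A_n^{\Gamma_n}$ with trivial product. The copy of $P_n$ at the site
$1\in\Gamma_n$ embeds into $H_n$, and its subgroup $A_n$ is central in $H_n$.
The quotient map $\Gamma\to\Gamma_n$ and the map $\psi_n$ define a
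homomorphism $\phi_n:\Lambda\to H_n$. We extend $\theta_{n,j}$ to $H_n$ by
$$\theta_{n,j}\big((g_x)_{x\in\Gamma_n},\gamma\big)=\prod_{x}\theta_{n,j}(g_x).$$
By (\ref{theta}) this is well defined, and for $g\in H_n$, $s\in S_\Lambda$
and $a\in A_n$,
\begin{equation}\label{theta2}
|\theta_{n,j}(g\phi_n(s))-\theta_{n,j}(g)|\leq\frac{4\pi}{m_n},\qquad
\theta_{n,j}(ga)=e^{2\pi\mathrm{i}a_j/3}\,\theta_{n,j}(g).
\end{equation}

Put $H_{\leq n}=H_1\times\dots\times H_n$ and $\Phi_n=(\phi_1,\dots,\phi_n)$.
We make $W_n\times H_{\leq n}$ an $A_n$-graph of rank $2D$, the group $A_n$
acting on the factor $H_n$. Partition the edges of $W_n$ into $2D-1$
matchings. Each matching defines the permutation
$$(w,g)\mapsto\big(w',g\,\Phi_n(w^{-1}w')\big),$$
where $w'$ is the partner of $w$, or $w$ itself if $w$ is unmatched. The last
permutation is
$$(w,g)\mapsto\big(w,g\,\Phi_n(s_{i(w)})\big).$$
We call $w^{-1}w'$, respectively $s_{i(w)}$, the \emph{value} of the
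corresponding oriented edge. The reversed edge has the inverse value. Values
belong to $S_\Lambda$.

\begin{lem}\label{gap}
The $A_n$-graph $W_n\times H_{\leq n}$ has a $(c_0/2000,m_n)$-gap.
\end{lem}

\bpr We use counting measures in this proof. Let $f$ have a nontrivial type
$\chi$, and put $\lambda=c_0\min(1,|\chi|/m_n^2)$, so that
$c_0/m_n^2\leq\lambda\leq1$. Let $\mathcal H$ be the space of functions of
type $\chi$ on $H_{\leq n}$, with the representation $\rho$ by right
translations. For $w\in\Gamma$ with image $x=\bar w$ in $\Gamma_n$, the
operator
$$B_{x,i}=\rho\big(\Phi_n(ws_iw^{-1})\big)-1$$
depends only on $x$ and $i$, and has norm at most $2$. Lemma~\ref{finite},
applied to the subgroup $P_1\times\dots\times P_n$ and to the vector
$\rho(\Phi_n(w))^{-1}v$, gives
\begin{equation}\label{site}
\sum_i\|B_{x,i}v\|^2\geq\lambda\|v\|^2\qquad(x\in\Gamma_n,\ v\in\mathcal H).
\end{equation}
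Define $F:W_n\to\mathcal H$ by $F(w)(g)=f(w,g\Phi_n(w))$. Then $\|F\|=\|f\|_2$
and
$$\|\nabla f\|_2^2=2\langle\Delta F,F\rangle+\sum_w\|B_{\bar w,i(w)}F(w)\|^2 .$$
Write $F=F_0+F_1$, with $F_0=\Pi F$. We have
$\|F_1\|^2\leq10\langle\Delta F,F\rangle\leq5\|\nabla f\|_2^2$.

For each $x$ and $i$, the function $w\mapsto B_{x,i}F_0(w)$ is fixed by $\Pi$,
and its norm is at most $2\|F_0\|$. The inequality of Lemma~\ref{color}
extends to $\mathcal H$-valued functions, and yields
$$\sum_{\bar w=x}\|B_{x,i}F_0(w)\|^2\leq
18\sum_{\bar w=x,\ i(w)=i}\|B_{x,i}F_0(w)\|^2+4\eta_n\|F_0\|^2 .$$
Sum over $x$ and $i$, and use (\ref{site}). Since
$72|\Gamma_n|\eta_n\leq\lambda/2$, we get
\begin{align*}
\frac\lambda2\|F_0\|^2&\leq18\sum_w\|B_{\bar w,i(w)}F_0(w)\|^2\\
&\leq36\sum_w\|B_{\bar w,i(w)}F(w)\|^2+144\|F_1\|^2\leq756\|\nabla f\|_2^2 .
\end{align*}
Hence
$\lambda\|f\|_2^2=\lambda\|F_0\|^2+\lambda\|F_1\|^2\leq2000\|\nabla f\|_2^2$.\epr

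Apply Lemma~\ref{girth}, with $R=n+2$, to a connected component of this graph.
Call $X_n'$ the result, and put $Z_n=X_n'/A_n$. Give the value $1$ to the
edges of the two new permutations, and pull back the values of the other
edges. Values are $A_n$-invariant, so they are defined on $Z_n$ and on its
covers. Let $\nu(\gamma)\in\Lambda$ be the product of the values along a path
$\gamma$.

Given $r\geq1$, let $Y_n$ be the $r$ times iterated homology cover of $Z_n$,
and let $\widehat X_n=X_n'\times_{Z_n}Y_n$. By $r$ applications of
Lemma~\ref{square}, this is a connected $A_n$-graph of rank $2D+2$ with a
$(c,m_n)$-gap, where $c$ does not depend on $n$.

\begin{lem}\label{holonomy}
Let $\gamma$ be a path in $\widehat X_n$ from $x$ to $ax$, with $a\in A_n$.
Then $\phi_n(\nu(\gamma))=a$, and $\phi_k(\nu(\gamma))=1$ for all $k\neq n$.
\end{lem}

\bpr Along $\gamma$, the coordinate in $H_{\leq n}$ is multiplied on the right
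by $\Phi_n(\nu(\gamma))$. As $a$ is central, this proves the claim for
$k\leq n$.

Let $k>n$. Let $z$ be the image of $x$ in $Z_n$, and $w_0$ its coordinate in
$W_n$. For every loop $\beta$ at $z$, the element $w_0\nu(\beta)w_0^{-1}$ is a
product of elements $ws_{i(w)}w^{-1}$ with $w\in W_n$. Their images in $H_k$
have order at most $2$. These images commute, since they lie at distinct sites,
$W_n$ being mapped injectively to $\Gamma_k$. So the homomorphism
$\phi_k\circ\nu:\pi_1(Z_n,z)\to H_k$ factors through $H_1(Z_n;\F_2)$. The
projection of $\gamma$ to $Y_n$ is closed, so its projection to $Z_n$ is
trivial in $H_1(Z_n;\F_2)$.\epr

\subsection{The group}

Apply Theorem~\ref{SC}(a) to $(Z_n)$. Replace the letter of each edge by the
pair consisting of this letter and of the value of the edge, for the chosen
orientation. The new alphabet $S$ is finite, and the condition in (a) still
holds, because the new label of a path determines the old one. Moreover, there
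is now a homomorphism $\nu$ from the free group $F(S)$ to $\Lambda$ which
sends the label of each path to its value.

Let $r$ and $\overline G$ be the integer and the group given by
Theorem~\ref{SC}(b). From now on $n$ runs over the retained subsequence, and
$Y_n,\widehat X_n$ are defined with this $r$. Using the maps
$\phi_n\circ\nu$, we define
$$G=\text{the image of }F(S)\text{ in }\ \overline G\times\prod_nH_n ,$$
and we equip it with the word metric associated with $S$.

The kernel of $G\to\overline G$ is normally generated by the images of the
labels of closed paths in the $Y_n$. These paths are exactly the projections
of the paths in $\widehat X_n$ from a point $x$ to a point $ax$. Every
$a\in A_n$ occurs, as $\widehat X_n$ is connected. By Lemma~\ref{holonomy},
the kernel is therefore the central subgroup $\bigoplus_nA_n$. Since
$\overline G$ has the Haagerup Property, this proves the last assertion of the
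theorem.

\medskip\noindent\emph{Proof of (ii).} By Lemma~\ref{holonomy}, the label of a
path in $\widehat X_n$ from $x$ to $ax$ represents $a$ in $G$. Reading labels
from a base point thus defines a $1$-Lipschitz map
$\iota_n:\widehat X_n\to G$, with $\iota_n(ax)=\iota_n(x)a$. Let
$p\in[2,\infty)\setminus I$, and let $F$ be a Lipschitz map from $G$ to an
$L^p$-space. Proposition~\ref{extrap}, applied to $F\circ\iota_n$, and
(\ref{param}) give
$$\sup_n\ \frac1{N_n}\sum_j\E_{x\in\widehat X_n}
\|F(\iota_n(x)e_{n,j})-F(\iota_n(x))\|^p<\infty .$$
The $e_{n,j}$ are pairwise distinct in $G$, so their word lengths tend to
infinity with $n$, uniformly in $j$. Hence $F$ is not a coarse embedding. As
before, the case $p<2$ follows from the case $p=2$.

\medskip\noindent\emph{Proof of (i).} Let $\rho_n$ be the representation of
$G$ by right translations on functions on $H_n$, and consider the cocycles
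$$b_{n,j}(g)=m_n\big(\rho_n(g)\theta_{n,j}-\theta_{n,j}\big).$$
By (\ref{theta2}), we have $\|b_{n,j}(s)\|_\infty\leq4\pi$ for $s\in S$. Also,
if $a\in\bigoplus_nA_n$ has a nonzero coordinate at $(n,j)$, then $b_{n,j}(a)$
has constant modulus $\sqrt3\,m_n$.

Let $p\in I$. The $\ell^p$-sum
$$b=\bigoplus_{n,j}n^{-2}N_n^{-1/p}\,b_{n,j}$$
converges on the generators. So it is a cocycle for an isometric
representation of $G$ on a space isometric to $\ell^p$. If the component of
$a$ in $A_n$ is nontrivial, then $\|b(a)\|\geq n^{-2}m_nN_n^{-1/p}$. By
(\ref{param}) and the finiteness of the $A_n$, the restriction of $b$ to
$\bigoplus_nA_n$ is proper. Since $\|b(ga)\|\geq\|b(a)\|-\|b(g)\|$, it is
proper on each coset of this subgroup. Let $\bar b$ be a proper
$\ell^p$-cocycle of $\overline G$, pulled back to $G$. A set on which $\bar b$
is bounded meets only finitely many cosets. Hence $b\oplus\bar b$ is proper.

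\medskip\noindent\emph{Proof of (iii).} Let $\Omega\subset G$ be infinite. It
is enough to find a cocycle $b'$ of a unitary representation which is
unbounded on $\Omega$. Indeed, by Schoenberg's theorem the functions
$\exp(-\|b'\|^2/k)$ are positive definite, and they tend to $1$ pointwise but
not uniformly on $\Omega$.

If $\Omega$ has infinite image in $\overline G$, take a proper Hilbert cocycle
of $\overline G$. Otherwise, $\Omega$ contains infinitely many elements
$ga^{(t)}$, with $g$ fixed and $a^{(t)}\in\bigoplus_nA_n$. After extraction,
$a^{(t)}$ has a nonzero coordinate at some $(n_t,j_t)$, where
$n_1<n_2<\cdots$. The Hilbert sum
$$b'=\bigoplus_tn_t^{-2}\,b_{n_t,j_t}$$
converges on the generators, and
$\|b'(ga^{(t)})\|\geq n_t^{-2}3^{n_t}-\|b'(g)\|\to\infty$.\epr

\end{document}
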